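\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Bc}{\mathcal{B}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gin}{gin}
\DeclareMathOperator{\gT}{gT}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lemma}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\bf Definition}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\title[The Eisenbud--Goto Conjecture in Dimensions Three and Four]{The Eisenbud--Goto Conjecture for Smooth Threefolds and Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

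\begin{document}

\begin{abstract}
We prove that in characteristic $0$ a smooth nondegenerate projective variety $X$ of dimension at most four has Castelnuovo--Mumford regularity at most $\deg X-\codim X+1$. This settles the Eisenbud--Goto conjecture for smooth threefolds and fourfolds. For these varieties the dimension and the multiplicities of the generic tropical variety therefore give a sharp bound for the degrees of the generators of the reverse lexicographic generic initial ideal. The main tool is a perturbation by adjoint forms, which removes the contribution of multisecant lines from the method of generic projections.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a graded ideal in a polynomial ring $S$ over an algebraically closed field of characteristic $0$. In generic coordinates many invariants of $I$ become combinatorial. For example, the Castelnuovo--Mumford regularity of $I$ is the largest degree of a minimal generator of its reverse lexicographic generic initial ideal; see \cite{BAST}. A much coarser object is the generic tropical variety $\gT(I)$ of R\"omer and Schmitz \cite{RS1,RS2}. It has the same dimension as $S/I$, its fan structure carries information on the depth, and each of its maximal cones has the multiplicity of $S/I$. One would like to know to what extent such data control the degrees in a Gr\"obner basis. If $I$ is the ideal of a nondegenerate variety $X\subset\PP^r$ of degree $d$ and codimension $e$, then Eisenbud and Goto \cite{EG} conjectured that
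\begin{equation}\label{EG}
\reg I\leq d-e+1.
\end{equation}

For singular varieties this is false by the work of McCullough and Peeva \cite{MP}. The smooth case, which goes back to Castelnuovo and to \cite{GLP}, remains a central problem. The bound was proved for curves by Gruson, Lazarsfeld and Peskine \cite{GLP} and for smooth surfaces by Lazarsfeld \cite{LA}, following Pinkham \cite{PI}. For smooth threefolds it was obtained by Ran \cite{RA1} if $r\geq9$ and by Kwak \cite{KW2} if $r=5$. Without restrictions on $r$, Kwak \cite{KW1} proved the bound $d-e+2$ for smooth threefolds and $d-e+5$ for smooth fourfolds; see \cite{NP} for an extension to threefolds with rational singularities. In arbitrary dimension $n$ and codimension $e\geq2$, Kwak and Park \cite{KP} showed that $\reg I\leq n(d-2)+1$.

In this paper we prove \eqref{EG} for all smooth threefolds and all smooth fourfolds (Theorem \ref{main}). We do not settle the conjecture in dimension five or more. As in \cite{LA,KW1} we use a generic projection $\pi\colon X\to\PP^{n+1}$ and present $\pi_*\Oc_X$ as a quotient of a sum of line bundles with kernel $E$. Collinear points in the fibers of $\pi$ force generators of degree $3$ and $4$, and these cause the excess in the known bounds. Our new idea is to cancel these generators. The natural map from $E$ to the corresponding line bundles is not surjective, but it becomes surjective after a perturbation by forms in $H^0(\omega_X(n-1))$ and $H^0(\omega_X(n-2))$. The reason is the nonvanishing of a quadratic form defined by residues. We also show that the multisecant lines in question do not occur on varieties which lack these forms. This part uses local differential geometry in the spirit of Ran \cite{RA1,RA2}.

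The sections are arranged in the following way. In Section 2 we fix notation and state the results that we quote. Section 3 reduces \eqref{EG} to the existence of a surjection of vector bundles and treats the case $e<n$. In Section 4 we study the families of multisecant lines which appear in generic projections. The residue form is introduced in Section 5. In Section 6 we construct the surjection, prove the main theorem and draw the consequence for generic initial ideals.

\section{Preliminaries}

The ground field $K$ is algebraically closed of characteristic $0$. Our results are not affected by extensions of such fields, so in the proofs we take $K=\mathbb{C}$ and use analytic neighborhoods. Unless stated otherwise, $X\subset\PP^r$ is a smooth irreducible nondegenerate variety of dimension $n\in\{3,4\}$, codimension $e\geq2$ and degree $d$. We write $T_pX\subset\PP^r$ for its embedded tangent space at $p$. Linear spans are denoted by $\langle\ \rangle$, and $\hat M\subset K^{r+1}$ is the vector space underlying a linear space $M$. Intersections are taken as schemes.

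A coherent sheaf $G$ on a projective space is \emph{$m$-regular} if $H^i(G(m-i))=0$ for all $i>0$. The least $m$ for which the ideal sheaf $\Ic_X$ is $m$-regular is denoted by $\reg X$. It equals the regularity of the ideal of $X$. If a vector bundle $G$ is $m$-regular, then $\bigwedge^iG$ is $im$-regular; see \cite[Section 1.8]{PAG}.

Let $\Lambda\subset\PP^r$ be a linear space of dimension $e-2$ disjoint from $X$ and let $\pi\colon X\to P=\PP^{n+1}$ be the projection from $\Lambda$. A point $q\in P$ corresponds to a linear space $\Pi_q\supset\Lambda$ of dimension $e-1$, and the fiber over $q$ is the finite scheme $Z_q=X\cap\Pi_q$.

\begin{thm}\label{mather}
For general $\Lambda$ the following statements hold.
\begin{enumerate}
\item The map $\pi$ is birational onto a hypersurface $\overline X$. The set of all $q$ such that $Z_q$ has length at least $\ell$ has dimension at most $n+1-\ell$.
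\item If $\ell_1,\ell_2,\ldots$ are the lengths of the connected components of $Z_q$, then $\sum_i(2\ell_i-1)\leq n+1$.
\item If $Z_q$ has length $n+1$, then it is reduced and the $n+1$ smooth branches of $\overline X$ at $q$ meet transversally.
\item Only finitely many points of $\Lambda$ lie on a line which meets $X$ in length at least $4$.
\end{enumerate}
\end{thm}

The first three statements are consequences of Mather's transversality theorem \cite{MA}; see also \cite{KW1} and \cite[Section 2]{BE}. The last one holds because these lines sweep out a variety of dimension at most $\lfloor 4n/3\rfloor+1=n+2$ by \cite[Theorem 1.5]{BE}. We will also use a theorem of Noma \cite{NO}.

\begin{thm}\label{noma}
The points $o\in\PP^r$ such that the projection from $o$ does not map $X$ birationally onto its image form a set of dimension at most $1$.
\end{thm}

Next we collect what we need from adjunction theory. A \emph{scroll over a curve} is a $\PP^{n-1}$-bundle over a curve whose fibers are linear subspaces of $\PP^r$.

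\begin{prop}\label{adjunction}
If $X$ is not a scroll over a curve, then $H^0(\omega_X(n-1))\neq0$. If in addition $n=4$ and $H^0(\omega_X(2))=0$, then one of the following holds.
\begin{enumerate}
\item We have $\omega_X\cong\Oc_X(-3)$ and $d\leq6$.
\item $X$ is the blow-up of $\PP^4$ in a finite, possibly empty, set and is embedded by a linear system of quadrics.
\item $X$ maps onto a surface with a plane as general fiber.
\item $X$ maps onto a curve with a smooth quadric threefold as general fiber.
\end{enumerate}
\end{prop}

\begin{proof}
The bundle $\omega_X(n-1)$ is globally generated by \cite{SV}. Let $n=4$. If $\omega_X\cong\Oc_X(-3)$, then $d\leq6$ by \cite[Section 8]{FU}. Assume that none of the four cases occurs. By \cite[Section 7.3]{BS} the variety $X$ is then the blow-up of a smooth fourfold $X'$ in a finite set, with exceptional divisor $D$, such that $\Oc_X(1)\otimes\Oc_X(D)$ is the pull-back of an ample bundle $H$ and $\omega_{X'}\otimes H^2$ is nef. The image $X''\in|H|$ of a general hyperplane section of $X$ is a smooth threefold on which $\omega_{X''}\otimes H$ is nef. By H\"oring's theorem \cite{HO} such an adjoint bundle on a threefold has a nonzero section. This section lifts to $\omega_{X'}\otimes H^2$ by Kodaira vanishing. The latter bundle pulls back to $\omega_X(2)\otimes\Oc_X(-D)$, so $H^0(\omega_X(2))\neq0$.
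\end{proof}

The last statement of this section is well known.

\begin{lemma}\label{secant}
If a line $L\not\subset X$ meets $X$ in length $\ell$, then $\ell\leq d-e+1$. If $X$ has positive sectional genus, then $\ell\leq d-e$.
\end{lemma}

\begin{proof}
The scheme $X\cap L$ has embedding dimension at most $1$. Together with Bertini's theorem this shows that a general $\PP^{e+1}$ containing $L$ meets $X$ in a smooth irreducible nondegenerate curve. The hyperplanes through $L$ give $e$ independent sections of a line bundle of degree $d-\ell$ on this curve.
\end{proof}

\section{Generic Projections and Regularity}

From now on $\Lambda$ is general. In this section we recall the construction of Lazarsfeld \cite{LA} and Kwak \cite{KW1} and isolate the statement which makes it sharp.

\begin{defn}
A point $q\in P$ is called \emph{special} if some line $L_q\subset\Pi_q$ meets $X$ in length at least $4$. By Theorem \ref{mather} the line $L_q$ is unique and there are three types of special points:
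\begin{enumerate}
\item[(A)] $Z_q=X\cap L_q$ has length $4$ and at least three distinct points.
\item[(B)] $Z_q$ consists of five reduced points, exactly four of which lie on $L_q$.
\item[(C)] $Z_q$ consists of five reduced points on $L_q$.
\end{enumerate}
Types B and C can only occur for $n=4$. We set $k=2$ if there are no special points, $k=4$ if there is a point of type C, and $k=3$ otherwise.
\end{defn}

If $q$ is not special, then $Z_q$ imposes independent conditions on quadrics. Indeed, the Hilbert function of a finite scheme increases strictly until it reaches the length. This leaves only the classical case of five coplanar points of which no four are collinear.

Choose coordinates $x_0,\ldots,x_{n+1},y_1,\ldots,y_{e-1}$ on $\PP^r$ such that the $x_i$ define $\Lambda$. By Theorem \ref{mather}(4) we may assume that $y=y_1$ does not vanish at any of the points $L_q\cap\Lambda$. Then $y$ induces an affine coordinate on each $L_q\setminus\Lambda$. Set
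$$F_2=\Oc_P\oplus\Oc_P(-1)^{e-1}\oplus\Oc_P(-2)^{\binom e2},\qquad F'=\bigoplus_{j=3}^k\Oc_P(-j),\qquad F=F_2\oplus F'.$$
The monomials of degree at most $2$ in the $y_i$ and the powers $y^j$ for $3\leq j\leq k$ define a map $F\to\pi_*\Oc_X$. It is surjective on every fiber, so we obtain an exact sequence
\begin{equation}\label{E}
0\longrightarrow E\longrightarrow F\longrightarrow\pi_*\Oc_X\longrightarrow0.
\end{equation}
Since $\pi_*\Oc_X$ is Cohen--Macaulay of codimension $1$, the sheaf $E$ is a vector bundle with $\rk E=\rk F$ and $c_1(E)=c_1(F)-d$.

If $E$ is $m$-regular for some $m\geq0$, then $\reg X\leq m$. In fact, $H^1(E(m-1))=0$ implies that every section of $\Oc_X(m-1)$ is given by a polynomial, and $H^i(\Oc_X(m-1-i))$ embeds into $H^{i+1}(E(m-1-i))=0$ for $1\leq i\leq n$. The regularity of $E$ is estimated by the following argument from \cite{LA}.

\begin{lemma}\label{wedge}
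Let $G$ be a vector bundle on $P$ and $a\in\mathbb{Z}$ such that $H^j(G(a-1-j))=0$ for $0\leq j\leq n$. Then $G$ is $m$-regular for $m=-c_1(G)-a(\rk G-1)$.
\end{lemma}

\begin{proof}
By Serre duality $G^*$ is $(-a)$-regular, and $G\cong\bigwedge^{\rk G-1}G^*\otimes\det G$.
\end{proof}

\begin{prop}\label{criterion}
If there exists a surjection $E\to F'$, then $\reg X\leq d-e+1$. In particular, this bound holds if $k=2$.
\end{prop}

\begin{proof}
We have $H^0(E(1))=0$ because $X$ is nondegenerate, and $H^1(E)=0$ because $H^0(\Oc_X)=K$. For $2\leq j\leq n$ Kodaira vanishing gives $H^j(E(1-j))=H^{j-1}(\Oc_X(1-j))=0$. Let $E'$ be the kernel of the surjection. As $H^{j-1}(F'(1-j))=0$ for $1\leq j\leq n$, the same vanishing holds for $E'$. Moreover, $\rk E'=\rk F_2$ and $c_1(E')=c_1(F_2)-d$. By Lemma \ref{wedge} with $a=2$ the bundle $E'$ is $m$-regular for
$$m=d+(e-1)+2\binom e2-2\left(e-1+\binom e2\right)=d-e+1.$$
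If $F'\neq0$, then $k<m$ by Lemma \ref{secant}. So $F'$ is $m$-regular, and hence so is $E$.
\end{proof}

In small codimension one can apply Lemma \ref{wedge} with $a=3$ instead. This observation is due to Kwak \cite{KW2,KW3}.

\begin{prop}\label{small}
If $e<n$, then $\reg X\leq d-e+1$.
\end{prop}

\begin{proof}
We have $e\in\{2,3\}$ and may assume $k\geq3$. By Barth's theorem \cite{BA} we know that $H^1(\Oc_X)=0$. By Zak's theorems on linear normality and on Severi varieties \cite{ZA}, $X$ is linearly normal unless it is a projection of the Segre variety $\PP^2\times\PP^2$ to $\PP^7$. In that case $d-e=3$ and the sectional genus is $1$, which contradicts $k\geq3$ by Lemma \ref{secant}.

Let $h=h^0(\Ic_X(2))=h^0(E(2))$. The lines meeting $X$ in length at least $4$ sweep out a variety of dimension at least $n+2$, because it meets the general $\Lambda$. Every quadric through $X$ is irreducible and contains this variety. Hence $h\leq e-2$. By the vanishing in the previous proof $E^*(-2)$ is globally generated. Every nonzero map $E^*(-2)\to\Oc_P$ therefore splits, and $E\cong E'\oplus\Oc_P(-2)^h$ with $H^0(E'(2))=0$.

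For $1\leq j\leq n$ we have $H^j(E'(2-j))=0$. This follows from linear normality for $j=1$, from $H^1(\Oc_X)=0$ for $j=2$ and from Kodaira vanishing for $j\geq3$. By Lemma \ref{wedge} with $a=3$ the regularity of $E'$ is at most
$$d-2(e-1)-\binom e2+1+h\leq d-e+1.$$
Since $d-e+1\geq2$, the same bound holds for $E$.
\end{proof}

\section{Families of Multisecant Lines}

In view of Proposition \ref{small} we assume in this and the next section that $e\geq n$, that is $r\geq2n$. We will show that the general line in a family which contributes special points is a birational center of projection, and that such a family forces $X$ to carry adjoint forms.

\begin{defn}
Let $\Sigma$ be an irreducible locally closed set of lines, each meeting $X$ in a finite scheme of the same length $\ell\geq4$. We call $\Sigma$ a \emph{filling family of length $\ell$} if the union of its lines has dimension at least $n+2$.
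\end{defn}

A family is filling exactly if the general $\Lambda$ meets one of its lines. So there is a filling family if $k\geq3$, and one of length $5$ if $k=4$. Dense open subsets of filling families are filling. By Theorem \ref{mather}(2) the general member of a filling family therefore meets $X$ in at least three distinct points $p_i$, with lengths $\ell_i\leq2$.

Every filling family contains one of dimension $n+1$, obtained by taking general hyperplane sections. Let $\Sigma$ be such a family and let $L\in\Sigma$ be general. Near $L$ the lines are spanned by holomorphic maps $a,b$ from $\Sigma$ to $K^{r+1}$. For $t\in K$ consider the linear map
$$\mu_t\colon T_L\Sigma\longrightarrow K^{r+1}/\hat L,\qquad v\longmapsto\partial_va+t\,\partial_vb.$$
It is injective for general $t$, since $\Sigma$ is filling. Taking for $b$ a general point of $L$ we may assume that $v\mapsto\partial_vb$ is injective modulo $\hat L$, and that $p_i=a+t_ib$ with holomorphic functions $t_i$. Set $\kappa(t)=\dim\ker\mu_t$, and let $T\subset\PP^r$ be spanned by $L$ and all vectors $\partial_va$ and $\partial_vb$.

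\begin{lemma}\label{pencil}
With this notation we have:
\begin{enumerate}
\item $\kappa(t_i)\geq\ell_i$. If equality holds, then $T_{p_i}X\subset T$.
\item The sum of the kernels of all $\mu_t$ is direct, and $\rk\mu_t\geq2$ for every $t$.
\item $\dim T\leq2n+3-\sum_t\kappa(t)\leq2n-1$. In particular, $X\not\subset T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\mu_{t_i}(v)=\partial_vp_i$ modulo $\hat L$. So the image of $\mu_{t_i}$ lies in $(\hat T_{p_i}X+\hat L)/\hat L$. This space has dimension $n+1-\ell_i$, because $L$ is tangent to $X$ at $p_i$ exactly if $\ell_i=2$.

(2) Suppose that $\sum_tv_t=0$ with $v_t\in\ker\mu_t$. Applying $v\mapsto\partial_va$ and using the injectivity of $v\mapsto\partial_vb$ we get $\sum_tt\,v_t=0$. As for eigenvectors it follows that all $v_t$ vanish. For each $t$ at least two of the $t_i$ are different from $t$, so $\kappa(t)\leq n-1$.

(3) For $v\in\ker\mu_t$ the vectors $\partial_va$ and $\partial_vb$ are proportional modulo $\hat L$. Hence $\dim\hat T/\hat L\leq2(n+1)-\sum_t\kappa(t)$, and $\sum_t\kappa(t)\geq4$ by (1).
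\end{proof}

\begin{prop}\label{birational}
The projection from the general line of a filling family maps $X$ birationally onto its image.
\end{prop}

\begin{proof}
Otherwise there is a filling family $\Sigma$ of dimension $n+1$ in which no line has this property. Near a general pair $(L,p)\in\Sigma\times X$ we can then choose a point $p'\in X\cap\langle L,p\rangle$ with $p'\neq p$ and $p'\notin L$ which depends holomorphically on $(L,p)$. By generic smoothness of the projection from $L$ we have $T_{p'}X\subset\langle L,T_pX\rangle$.

Represent the points by vectors with $p'=p+o$, where $0\neq o=\alpha a+\beta b\in\hat L$. Differentiating along $\Sigma$ with $p$ fixed gives
$$\alpha\,\partial_va+\beta\,\partial_vb\in\hat T_pX+\hat L\quad\text{for all }v\in T_L\Sigma.$$
If the left hand side were injective in $v$ modulo $\hat L$, it would fill $(\hat T_pX+\hat L)/\hat L$. Then $p\in T$, which contradicts Lemma \ref{pencil}(3). So $o$ represents one of the finitely many points $a+tb$ with $\kappa(t)>0$, and this point does not depend on $p$. The projection from it identifies $p$ and $p'$ and is not birational on $X$. As $L$ varies, the point moves in a set of dimension at least $\rk\mu_t\geq2$. This contradicts Theorem \ref{noma}.
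\end{proof}

We now go through the exceptions in Proposition \ref{adjunction}.

\begin{prop}\label{scroll}
If $X$ has a filling family, then $X$ is not a scroll over a curve.
\end{prop}

\begin{proof}
Assume that $X$ is a scroll over $C$, and let $\Sigma$ and $L$ be as in Lemma \ref{pencil}. The fibers $M_i$ through the points $p_i$ are distinct, since $L\not\subset X$, and hence disjoint. At most one index satisfies $\kappa(t_i)>\ell_i$, so at least two of the $M_i$ lie in $T$. Thus $\dim T=2n-1$ and $\sum_t\kappa(t)=4$. It follows that $T$ contains every $T_{p_i}X$ and is spanned by any two of the $M_i$.

As $X\not\subset T$, only finitely many fibers lie in $T=\langle M_1,M_2\rangle$. So $M_1$ and $M_2$ determine $M_3$ up to finitely many choices, and $L$ is the unique line through $p_1$ which meets $M_2$ and $M_3$. Hence the map $L\mapsto(p_1,M_2)$ to $X\times C$ has finite fibers, and its image is Zariski dense because $\dim\Sigma=n+1$.

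Therefore $T_pX\subset\langle M,M'\rangle$ for a general point $p$, the fiber $M$ through $p$ and a general fiber $M'$. The projection of $X$ from $M'$ then has dimension $n-1$ and coincides with the image of $M$. This gives $X\subset\langle M,M'\rangle$, contrary to $r\geq2n$.
\end{proof}

\begin{prop}\label{five}
If $n=4$ and $X$ has a filling family of length $5$, then $H^0(\omega_X(2))\neq0$.
\end{prop}

\begin{proof}
Let $\Sigma$ be such a family of dimension $5$ and $L\in\Sigma$ general. It meets $X$ in five reduced points. By Lemma \ref{pencil} there is a basis $v_1,\ldots,v_5$ of $T_L\Sigma$ with $\mu_t(v_j)=(t-t_j)\nu_j$, where $\nu_1,\ldots,\nu_5$ is a basis of $\hat T/\hat L$. Let $\zeta_1,\ldots,\zeta_5$ be the basis dual to the $v_j$. The space $T$ has dimension $6$ and contains all $T_{p_i}X$. The differential of the map $p_i$ from $\Sigma$ to $X$ has kernel $Kv_i$. So each $p_i$ is a general point of $X$, and the $\zeta_j$ with $j\neq i$ are coordinates on the Zariski tangent space of $X$ at $p_i$.

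Let $\xi$ be a linear form vanishing on $T$. The functions $\xi(a)$ and $\xi(b)$ vanish to second order at $L$. Let $H_a$ and $H_b$ be their Hessians. Then $H_a+t_iH_b$ is the pull-back of the Hessian of $\xi|_X$ at $p_i$, so it has $v_i$ in its kernel. For $i\neq j$ this gives $H_a(v_i,v_j)=H_b(v_i,v_j)=0$, and we obtain
$$H_a+tH_b=\sum_{j=1}^5\gamma_j(t-t_j)\zeta_j^2$$
for some $\gamma=\gamma(\xi)\in K^5$. Let $\Gamma\subset K^5$ be the space of all these vectors. The Hessian of $\xi|_X$ at $p_i$ is $h_i^\gamma=\sum_{j\neq i}\gamma_j(t_i-t_j)\zeta_j^2$. Its rank is $|\supp\gamma\setminus\{i\}|$.

We claim that $\dim\Gamma\geq2$. The closure $Y$ of the union of the lines contains $X$, and the quadrics $H_a+tH_b$ make up its second fundamental form at a general point $a+tb$. Suppose that $\Gamma$ is zero or is spanned by a vector with at least two nonzero entries. Then no nonzero cubic has all its partial derivatives in this system of quadrics. So the third fundamental form of $Y$ vanishes, and $Y$ lies in its second osculating space; see \cite[Section 1]{GH2}. That space has dimension at most $7<r$, a contradiction. Suppose next that $\Gamma$ is spanned by a vector with support $\{1\}$. Then the differential of $L\mapsto T$ has kernel $\{\zeta_1=0\}$. So $p_1$ maps a fiber of $L\mapsto T$ onto an open subset of $X$, and $X\subset T$. This contradiction proves the claim.

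By Proposition \ref{scroll} it remains to exclude the four cases of Proposition \ref{adjunction}.

(1) Here the sectional genus is $1$, and Lemma \ref{secant} gives $5\leq d-e\leq2$.

(2) Choose $\xi$ with $\gamma(\xi)\neq0$. It defines a quadric in $\PP^4$ which is singular at five points. The Hessian at each of them has the rank of the quadric. So $|\supp\gamma\setminus\{i\}|$ is independent of $i$ and hence equal to $4$. But a quadric of rank $4$ in $\PP^4$ has only one singular point.

(3) The fibers through the $p_i$ are disjoint planes. Let $W_i$ be their two-dimensional Zariski tangent spaces at the $p_i$. The restrictions $\zeta_j|_{W_i}$ with $j\neq i$ span $W_i^*$, so the linear relations among their squares form a space of dimension at most $2$. Every $h_i^\gamma$ gives such a relation. Viewing the $\gamma_j$ as linear forms on $\Gamma$, we see that any four of them span a space of dimension at most $2$. Thus $\dim\Gamma=2$.

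Call $i$ regular if the $\gamma_j$ with $j\neq i$ span $\Gamma^*$. At most two indices are not regular. For a regular $i$ the relations form a plane and all come from $\Gamma$. So the nonzero $\zeta_j|_{W_i}$ fall into exactly two proportionality classes. Moreover, for $j\neq i$ we have $\gamma_j=0$ if and only if $\zeta_j|_{W_i}$ is alone in its class, and in this case $W_i$ contains the image of $v_j$. If some $\gamma_j$ were zero, this would hold for two regular indices $i\neq j$. The corresponding planes would have the common direction $\nu_j$ modulo $L$. They would lie in a $\PP^4$ and meet.

Hence no $\gamma_j$ is zero, and for every regular $i$ the remaining four $\gamma_j$ form two pairs of proportional forms. Say $i=5$ is regular with pairs $\{\gamma_1,\gamma_2\}$ and $\{\gamma_3,\gamma_4\}$. Then $1$ and $3$ are regular as well. So $\gamma_5$ is proportional to both $\gamma_2$ and $\gamma_4$, which is impossible.

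(4) Let $\varphi$ be the fibration, $Q_i$ the fiber through $p_i$ and $\tau_i$ the differential of $\varphi\circ p_i$. On the hyperplane $\tau_i=0$ every $h_i^\gamma$ restricts to a multiple of the second fundamental form of $Q_i$, which has rank $3$. This has two consequences. First, if $\supp\gamma\setminus\{i\}$ has one or two elements, then $\tau_i$ divides $h_i^\gamma$, so $\tau_i$ involves exactly the $\zeta_j$ with $j\in\supp\gamma\setminus\{i\}$. Second, as $\dim\Gamma\geq2$, for every $i$ there is $0\neq\gamma\in\Gamma$ with $|\supp\gamma\setminus\{i\}|\leq2$.

Suppose that all nonzero vectors of $\Gamma$ have at least three nonzero entries. Then every index lies in a support of size $3$. Two different supports of this size share an index $i$, and they give two incompatible descriptions of $\tau_i$. So we may assume that some $\gamma$ has support $\{1,2\}$ or $\{1\}$.

If the support is $\{1,2\}$, then $\tau_1$ is proportional to $\zeta_2$ and $\tau_2$ to $\zeta_1$. In particular, $Q_1\neq Q_2$. The three-dimensional spaces $T_{p_1}Q_1$ and $T_{p_2}Q_2$ lie in $\langle L,\nu_3,\nu_4,\nu_5\rangle=\PP^4$ and share a plane. Both quadrics contain a curve in this plane, so the distinct fibers $Q_1$ and $Q_2$ meet. This is absurd.

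If the support is $\{1\}$, then $\tau_2$ and $\tau_3$ are proportional to $\zeta_1$. The spaces $T_{p_2}Q_2$ and $T_{p_3}Q_3$ lie in $\langle L,\nu_2,\ldots,\nu_5\rangle=\PP^5$ and share a line, so $\dim\langle Q_2,Q_3\rangle\leq7$. Along the level set of $\varphi\circ p_2$ through $L$ both $Q_2$ and $Q_3$ are constant, so its lines lie in $\langle Q_2,Q_3\rangle$. But $p_1$ maps this level set onto an open subset of $X$. This contradicts $r\geq8$.
\end{proof}

Propositions \ref{adjunction}, \ref{scroll} and \ref{five} together give the forms that we need.

\begin{cor}\label{forms}
We have $H^0(\omega_X(n+2-j))\neq0$ for $3\leq j\leq k$.
\end{cor}

\section{Residues of Adjoint Forms}

In this section we assume $k\geq3$ and fix nonzero forms $\eta_j\in H^0(\omega_X(n+2-j))$ for $3\leq j\leq k$. The aim is to attach quadratic forms to the special points, and to show that they do not vanish if $\Lambda$ is general with respect to the $\eta_j$.

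Let $L\not\subset X$ be a line. We call a linear space $\Theta\supset L$ of dimension $e$ \emph{admissible} if $X\cap\Theta$ is the disjoint union of the scheme $X\cap L$ and a finite reduced set $\Delta$. The general $\Theta\supset L$ is admissible, by Bertini's theorem and because the ideal of $X\cap L$ in $X$ is locally generated by $n$ elements. Let $x_1,\ldots,x_n$ be equations of $\Theta$, and let $V$ be the $(e-1)$-dimensional space of linear forms on $\Theta$ which vanish on $L$.

\begin{defn}
Let $\Theta$ be admissible and let $h\in V$ define a hyperplane $\Pi\subset\Theta$ disjoint from $\Delta$. The \emph{residue form} of $\alpha\in H^0(\omega_X(n-1))$ is the quadratic form on $V$ given by
$$\Phi_\alpha(g)=\sum_{p\in\Delta}\Res_p\frac{\alpha\,g^2/h}{x_1\cdots x_n}=\sum_{p\in\Delta}\alpha_p\frac{g(p)^2}{h(p)}.$$
Here each $p$ is represented by a fixed vector, and the constant $\alpha_p$ is zero if and only if $\alpha$ vanishes at $p$.
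\end{defn}

For $g\in V$ the residues of $\alpha g/(x_1\cdots x_n)$ at the points of $L$ vanish, since $g\in(x_1,\ldots,x_n)$ locally on $X$. The residue theorem \cite[Chapter 5]{GH1} therefore gives $\sum_{p\in\Delta}\alpha_pg(p)=0$. It follows that $\Phi_\alpha$ descends to $V/Kh$. If $k=4$, it also follows that $\Phi_{h\eta_4}=0$. So for a linear form $\lambda$ the residue form $\Phi_{\lambda\eta_4}$ depends only on $\lambda|_\Pi$.

\begin{lemma}\label{poles}
Assume that the projection from $L$ is birational on $X$, and let $\Theta\supset L$ be general.
\begin{enumerate}
\item Only finitely many hyperplanes $\Pi$ as above satisfy $\Phi_{\eta_3}=0$.
\item If $k=4$, then $\Phi_{\eta_3}$ and $\Phi_{\lambda\eta_4}$ are linearly independent for general $h$ and $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection maps $\Delta$ bijectively onto a general linear section of an irreducible nondegenerate variety of codimension $e-2$. So $|\Delta|\geq e-1$, and by the general position theorem any $e-1$ points of $\Delta$ impose independent conditions on $V$. Moreover, the $\eta_j$ have no zero on $\Delta$.

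(1) Suppose that these hyperplanes form an infinite set. Fix $p\in\Delta$. The closure of this set in the projective space of $V$ then contains some $h_0$ with $h_0(p)=0$. The form $h_0$ vanishes on at most $e-2$ points of $\Delta$. Choose $g\in V$ vanishing on all of these except $p$, with $g(p)\neq0$. As a function of $h$, the product $h(p)\Phi_{\eta_3}(g)$ is regular and nonzero at $h_0$. This is a contradiction.

(2) Here $e\geq4$. Choose $h_0\in V$ vanishing at exactly two points $p,p'$ of $\Delta$, and $g,g'\in V$ with $g(p)=g'(p')=1$ and $g(p')=g'(p)=0$. Then
$$h(p)h(p')\bigl(\Phi_{g\eta_4}(g)\,\Phi_{g'\eta_4}(g')-\Phi_{g\eta_4}(g')\,\Phi_{g'\eta_4}(g)\bigr)$$
is regular and nonzero at $h_0$. So for general $h$ the map $\lambda\mapsto\Phi_{\lambda\eta_4}$ has rank at least $2$. Since $\Phi_{\eta_3}\neq0$ by (1), the claim follows.
\end{proof}

A dimension count now transfers this to all special points at once.

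\begin{prop}\label{generic}
Let $\Lambda$ be general and let $q$ be a special point with $L=L_q$ and $\Pi=\Pi_q$.
\begin{enumerate}
\item[(A)] If $q$ has type A, then $\Phi_{\eta_3}\neq0$ for some admissible $\Theta\supset\Pi$.
\item[(B)] If $q$ has type B, then $\eta_3$ does not vanish at the point $Z_q\setminus L$.
\item[(C)] If $q$ has type C and $\lambda$ cuts out $\Lambda$ on $\Pi$, then $\Phi_{\eta_3}$ and $\Phi_{\lambda\eta_4}$ are linearly independent for some admissible $\Theta\supset\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
We divide the set of lines meeting $X$ in length $4$ or $5$ into finitely many irreducible locally closed families of constant length. By Proposition \ref{birational} and Noetherian induction we can arrange that the projection from every member of each filling family is birational on $X$. The general $\Lambda$ meets no line of the other families.

Fix one of the filling families $\Sigma$, of length $\ell$. Let $J$ be the irreducible variety of pairs $(L,\Lambda)$ with $L\in\Sigma$, $\Lambda\cap L\neq\emptyset$ and $\Lambda\cap X=\emptyset$. By Theorem \ref{mather}(1) the fiber of $J$ over a general $\Lambda$ has dimension at most $n+1-\ell$. The pairs which violate our conditions form a constructible subset of $J$. So it suffices to show that for each fixed $L$ they have codimension at least $n+2-\ell$. For $\ell=5$ this is Lemma \ref{poles}(2).

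For $\ell=4$ the conditions depend only on $\Pi=\langle L,\Lambda\rangle$. We have to show that they fail in codimension at least $n-2$ in the Grassmannian $G_L$ of all $(e-1)$-planes containing $L$. The zero set of $\eta_3$ has dimension at most $n-1$, so the $\Pi$ which meet it outside $L$ have codimension at least $2$. This settles (B).

Let $\Xi\subset G_L$ be an irreducible locally closed set of codimension $c\leq n-3\leq1$ on which $X\cap\Pi=X\cap L$ and (A) fails. Its closure is $G_L$ or an ample divisor, so every $\Theta\supset L$ contains a member of the closure. The irreducible variety of flags $\Pi\subset\Theta$ with $\Pi\in\Xi$ therefore dominates the space of all $\Theta\supset L$. Its general fiber has dimension $e-2-c\geq e-n+1\geq1$. This contradicts Lemma \ref{poles}(1).
\end{proof}

\section{The Regularity Bound}

We keep the assumptions and the notation of Section 5, and take $\Lambda$ as in Proposition \ref{generic}. Let $\sigma_j\colon F\to\Oc_P(-j)$ be the projection onto the summand belonging to $y^j$. The map $(\sigma_j)_j\colon E\to F'$ is surjective away from the special points. We will perturb it by maps $\theta_j\colon E\to\Oc_P(-j)$ built from the forms $\eta_j$.

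Choose the coordinates on $P$ such that $x_0,\ldots,x_n$ have no common zero on $X$. They define a finite flat map $\rho\colon X\to\PP^n$. Let $\Bc$ be the pull-back of $\rho_*\Oc_X$ to $P^\circ=P\setminus\{(0:\ldots:0:1)\}$. The form $x_{n+1}$ gives two sections of $\Bc(1)$. We write $x$ for the one coming from $X$ and $z$ for the one coming from $P^\circ$. Multiplication by $z-x$ is an injection $\Bc(-1)\to\Bc$ with cokernel $\pi_*\Oc_X$, and the monomials defining \eqref{E} give a map $F\to\Bc$. Thus on $P^\circ$ we have an exact sequence of vector bundles
\begin{equation}\label{B}
0\longrightarrow E\longrightarrow F\oplus\Bc(-1)\longrightarrow\Bc\longrightarrow0,\qquad(u,b)\longmapsto u+(x-z)b.
\end{equation}
Using the trace $\Tr\colon\rho_*\omega_X\to\omega_{\PP^n}=\Oc(-n-1)$ we set $\theta_j(u,b)=\Tr(\eta_jb)$. This is a map $E\to\Oc_P(-j)$ on $P^\circ$, and it extends over the missing point.

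\begin{lemma}\label{coordinates}
A different choice of coordinates on $P$ changes $\theta_j$ only by a nonzero constant factor and by adding the restriction of a map $F\to\Oc_P(-j)$. Every such map vanishes on $F_2$.
\end{lemma}

\begin{proof}
Outside $\overline X$ we have $E=F$ and $\theta_j(u)=\Tr(\eta_ju/(z-x))$. Multiply this by the generator of $\omega_P(n+2)$ given by the coordinates. We obtain a twisted form with at most a simple pole along $\overline X$ and with Poincar\'e residue $\pm\eta_ju$. The generator is unique up to a constant. After rescaling, the difference of two versions of $\theta_j$ is therefore a rational map on $F$ without poles. The last statement holds because $j\geq3$.
\end{proof}

\begin{prop}\label{perturb}
For some $\varepsilon\in K$ the map $(\sigma_j+\varepsilon^{j-2}\theta_j)_{3\leq j\leq k}\colon E\to F'$ is surjective.
\end{prop}

\begin{proof}
Assume that this is false. Consider the triples consisting of $\varepsilon$, a point of $P$ and, up to scaling, a nonzero functional on the fiber of $F'$ which kills the image of this map. They form a variety which is proper and surjective over the $\varepsilon$-line. So it contains a formal arc, defined over $R=K[[s]]$, with $0\neq\varepsilon\in sR$. Let $q\in P$ be the point obtained for $s=0$. There the functional induces a nonzero functional on $\Oc_{Z_q}$ which kills all quadrics. Hence $q$ is special. Put $L=L_q$ and $\Pi=\Pi_q$.

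For types A and C we choose $\Theta$ as in Proposition \ref{generic}. For type B we take a general $\Theta\supset\Pi$ of dimension $e$, so that $X\cap\Theta$ is finite and is reduced at the points of $Z_q$. We change the coordinates on $P$ such that $x_1,\ldots,x_n$ define $\Theta$, the form $h=x_{n+1}$ defines $\Pi$ in $\Theta$, and $\lambda=x_0$ has no zero on $X\cap\Theta$. The constant factors from Lemma \ref{coordinates} are absorbed into the $\eta_j$. We trivialize all twists by setting $x_0=1$.

The functional along the arc now has coefficients $c_3,c_4\in R$, at least one of which is a unit. If $k=3$, all terms with index $4$ are to be omitted. Write
$$\varepsilon c_3\eta_3+\varepsilon^2c_4\lambda\eta_4=\delta\eta,$$
where $0\neq\delta\in sR$ generates the ideal $(\varepsilon c_3,\varepsilon^2c_4)$. The reduction $\bar\eta$ of $\eta$ modulo $s$ is a combination of $\eta_3$ and $\lambda\eta_4$ whose coefficients are not both zero.

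The pull-back $B$ of $\Bc$ along the arc is a finite free $R$-algebra with $B/sB=\Oc_{X\cap\Theta}$. It is a product of local factors, one for each point of $X\cap\Theta$. Our functional is defined on $F\oplus\Bc(-1)$ and vanishes on $E$ along the arc. By \eqref{B} it comes from an $R$-linear map $\psi\colon B\to R$. In view of Lemma \ref{coordinates} this map satisfies $\psi(y^j)\equiv c_j$ modulo $s$ and
\begin{align}
\psi(u)&=0&&\text{for all }u\in R[y_1,\ldots,y_{e-1}]\text{ of degree at most }2,\label{quadrics}\\
\psi((x-z)b)&=\delta\Tr(\eta b)&&\text{for all }b\in B.\label{trace}
\end{align}
Write $B=B'\times B''$, where $B'$ collects the points on $L$, and accordingly $\psi=\psi'+\psi''$. On the factors belonging to points outside $\Pi$ the element $x-z$ is a unit. By \eqref{trace} the map $\psi$ is given there by $b\mapsto\delta\Tr(\eta b/(x-z))$.

Let $g_0\in K[y_1,\ldots,y_{e-1}]$ be any polynomial of degree at most $1$ which vanishes on $L$. These polynomials represent all elements of $V/Kh$. By a \emph{lift} of $g_0$ we mean $g=g_0-\alpha-\beta y$ with $\alpha,\beta\in sR$. For types A and C the map $\psi''$ is divisible by $\delta$, and every lift satisfies
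\begin{equation}\label{leading}
\psi''(g^2)\equiv\delta\,\Phi_{\bar\eta}(g_0)\pmod{s\delta}.
\end{equation}

\emph{Types A and B.} The quadrics and $y^3$ span $\Oc_{Z_q}$, so $c_3$ is a unit and $\bar\eta$ is a nonzero multiple of $\eta_3$. We claim: if $\psi''$ is divisible by some $\delta'\in sR$, then $g_0$ has a lift $g$ with $\psi''(g^2)\in\delta'^2R$.

Indeed, $1,y,y^2,y^3$ is a basis of $B'$, and the image of $g_0$ lies in $sB'$. So we can choose a lift whose image in $B'$ is $\beta_2y^2+\beta_3y^3$ with $\beta_2,\beta_3\in R$. By \eqref{quadrics} both entries of
$$\begin{pmatrix}\psi'(g)\\ \psi'(yg)\end{pmatrix}=\begin{pmatrix}\psi'(y^2)&\psi'(y^3)\\ \psi'(y^3)&\psi'(y^4)\end{pmatrix}\begin{pmatrix}\beta_2\\ \beta_3\end{pmatrix}$$
lie in $\delta'R$. The matrix is invertible, since $\psi'(y^2)\equiv0$ and $\psi'(y^3)\equiv c_3$ modulo $s$. Hence $\beta_2,\beta_3\in\delta'R$, and $\psi''(g^2)=-\psi'(g^2)\in\delta'^2R$ as claimed.

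For type A we take $\delta'=\delta$. Then \eqref{leading} shows that $\Phi_{\eta_3}=0$, which contradicts Proposition \ref{generic}(A).

For type B let $p$ be the point $Z_q\setminus L$ and let $\psi_p$ be the value of $\psi$ on its idempotent. On this factor $x-z$ lies in $sR$, while $\eta_3(p)\neq0$ by Proposition \ref{generic}(B). So \eqref{trace} gives $\psi_p\neq0$ and $\delta\in s\psi_pR$. In particular, $\psi''$ is divisible by $\psi_p$. Choose $g_0$ with $g_0(p)\neq0$. Reducing $\psi(g_0)=0$ modulo $s$ shows that $\psi_p\in sR$. For every lift, $\psi''(g^2)$ is the product of $\psi_p$ and a unit. This contradicts the claim for $\delta'=\psi_p$.

\emph{Type C.} Now $B'=R^5$. For $b\in B$ let $b(p_i)\in R$ denote its components in $B'$, and write $\psi'(b)=\sum_{i=1}^5\psi_ib(p_i)$. Modulo $s$ this is a nonzero functional which kills the quadrics. So at least four of the $\psi_i$ are units, say $\psi_1,\ldots,\psi_4$.

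The elements $f_i=(x-z)(p_i)$ are the pull-backs of local equations of the five branches of $\overline X$. Let $f\in sR$ generate the ideal $(f_1,\ldots,f_5)$. By Theorem \ref{mather}(3) the arc in $P$ is constant modulo $f$. Since $\rho$ is \'etale at the $p_i$, it follows that $g_0(p_i)\in fR$ for all $i$. By \eqref{trace} we have $\psi_if_i\in\delta R$ for all $i$. Thus $f_1,\ldots,f_4\in\delta R$ and $\psi_5f\in\delta R$.

Choose the lift with $g(p_1)=g(p_2)=0$. Then $\alpha,\beta\in fR$, so $g(p_5)\in fR$ and $\psi_5g(p_5)\in\delta R$. Applying \eqref{quadrics} to $g$ and $yg$ we see that
$$\psi_3g(p_3)+\psi_4g(p_4)\quad\text{and}\quad\psi_3y(p_3)g(p_3)+\psi_4y(p_4)g(p_4)$$
lie in $\delta R$. As $y(p_3)-y(p_4)$ is a unit, $g(p_3)$ and $g(p_4)$ lie in $\delta R$. Therefore $\psi''(g^2)=-\psi'(g^2)\in s\delta R$. By \eqref{leading} we get $\Phi_{\bar\eta}=0$, which contradicts Proposition \ref{generic}(C).
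\end{proof}

This completes the preparations for our main result, in which the standing assumptions on $n$ and $e$ are dropped.

\begin{thm}\label{main}
Let $X\subsetneq\PP^r$ be a smooth irreducible nondegenerate variety of dimension at most $4$ over an algebraically closed field of characteristic $0$. Then
$$\reg X\leq\deg X-\codim X+1.$$
\end{thm}

\begin{proof}
This is clear for hypersurfaces, and it holds for curves and surfaces by \cite{GLP} and \cite{LA}. Let $n\in\{3,4\}$ and $e\geq2$. If $e<n$, we apply Proposition \ref{small}. If $k=2$, we apply Proposition \ref{criterion}. In the remaining case the forms $\eta_j$ exist by Corollary \ref{forms}. Proposition \ref{perturb} then gives a surjection $E\to F'$, and the bound follows from Proposition \ref{criterion}.
\end{proof}

In terms of generic coordinates the theorem takes the following form.

\begin{cor}
Let $I\subset S$ be the ideal of a variety as in Theorem \ref{main}, let $\succ$ be the degree reverse lexicographic order and let $C$ be any maximal cone of $\gT(I)\subset\mathbb{R}^{r+1}$, with multiplicity $m(C)$. Then every minimal generator of $\gin_\succ(I)$ has degree at most
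$$m(C)-\codim\gT(I)+1.$$
\end{cor}

\begin{proof}
By \cite[Corollary 3.3 and Theorem 6.8]{RS2} we have $\codim\gT(I)=e$ and $m(C)=d$. By \cite{BAST} the largest degree of a minimal generator of $\gin_\succ(I)$ is $\reg I$.
\end{proof}

\begin{rem}
The bound is sharp in every dimension and codimension covered by Theorem \ref{main}. Equality holds whenever some line meets $X$ in a finite scheme of length $d-e+1$, because every hypersurface of smaller degree through $X$ contains that line. Smooth rational normal scrolls are examples; see \cite{BER} for varieties with such lines in general.
\end{rem}

\begin{rem}
Our proof does not extend directly to dimension five. There a fiber of $\pi$ may consist of six points on a line or on a conic, and one would need an analogue of Proposition \ref{five} for the varieties with $H^0(\omega_X(n-3))=0$.
\end{rem}

\end{document}
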